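\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ex}{\overline{\mathbb{E}}\,}
\newcommand{\cg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sK}{\mathsf{K}}
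\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The classical field limit in infinite volume]{The classical field limit of the Lieb--Liniger dynamics in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Gibbs dynamics of the defocusing cubic nonlinear Schr\"odinger equation on the real line from the Lieb--Liniger Bose gas. For every chemical potential, and uniformly in the volume, the quantum field follows a classical solution up to a mean-square error $\hbar^{1/2-o(1)}$. The exponent $1/2$ is optimal. The main ingredient is a coupling of the quantum Gibbs state and the $\Phi^4_1$-measure, which is built from free energy estimates and a transport inequality.
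\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Bose gas with weak interactions and highly occupied thermal modes is expected to behave like a classical random field. In one dimension, this field should solve the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_t u+\Delta u=\kappa u+|u|^2u,
\end{equation}
and its law at each time should be the Gibbs measure of \eqref{eq:NLS}. Here $-\kappa\in\R$ is the chemical potential. This classical field approximation is a standard tool in physics, where it is applied to the Lieb--Liniger gas \cite{LL63} in the thermodynamic limit and for both signs of $\kappa$ (see e.g.\ \cite{BAKG12,DBDM20}). Its static part was first justified by Lewin, Nam, and Rougerie \cite{LNR15}, and then in higher dimensions in \cite{FKSS17,FKSS22,LNR21}. Accounts of the many later developments can be found in \cite{AFPR26,L26,NZZ26}. These works concern gases on a fixed torus or in a trap. In infinite volume, the static limit was obtained for lattice gases at small coupling in \cite{FKSS23}.

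Less is known about the dynamics. Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS19} proved that time-dependent correlation functions converge for bounded pair potentials on the circle or in a one-dimensional trap. They also reached the local equation \eqref{eq:NLS} on the circle, along potentials whose range tends to zero at an unspecified rate. Focusing interactions were treated by Rout and Sohinger \cite{RS23}. Recently, Nam, Zhu, and Zhu \cite{NZZ26} derived the renormalized Hartree dynamics on $\T^2$ and $\T^3$. In all three articles the torus or the trap is fixed. On the classical side, the Gibbs dynamics of \eqref{eq:NLS} on the whole line was constructed by Bourgain \cite{B00}, whose result was extended to the quintic equation by Bringmann and Staffilani \cite{BS25}. To our knowledge, it has remained open whether this infinite-volume dynamics arises from a quantum gas. We show that it does, starting from the contact interaction itself.

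\subsection{Main results}

Fix $\kappa\in\R$. Let $L\geq10$, let $\T_L:=\R/L\Z$, and let $\hbar>0$ be small. On the bosonic Fock space over $L^2(\T_L)$, let $\psi(x)$ be the annihilation operator, normalized by $[\psi(x),\psi^*(y)]=\hbar\delta(x-y)$. We write $\psi(f):=\int\overline f\psi\,\dd x$ and $\rho(\chi):=\int\chi\psi^*\psi\,\dd x$. The Lieb--Liniger Hamiltonian and its Gibbs state are
\begin{equation}\label{eq:H}
H:=\int_{\T_L}\Big(\psi^*(\kappa-\Delta)\psi+\tfrac12\psi^*\psi^*\psi\psi\Big)\dd x
\qquad\text{and}\qquad \Gamma:=Z^{-1}e^{-H}.
\end{equation}
On the $n$-particle sector, $H$ is given by the closed quadratic form $\hbar\sum_j(\kappa-\Delta_j)+\hbar^2\sum_{i<j}\delta(x_i-x_j)$ on symmetric $H^1$-functions. The time evolution is $\psi(t,x):=e^{itH/\hbar}\psi(x)e^{-itH/\hbar}$, and $\psi(t,f)$ and $\rho(t,\chi)$ are defined in the same way. After a change of units, the gas with Hamiltonian $-\sum\Delta_j+2c\sum\delta(x_i-x_j)$ at inverse temperature $\beta$ has the form \eqref{eq:H} with $\hbar=(4\beta c^2)^{1/3}$.

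For the classical model, let $\cg_L$ be the centered complex Gaussian measure with covariance $(1-\Delta)^{-1}$ on $\T_L$. The Gibbs measure is
\begin{equation}\label{eq:mu}
\dd\mu_L(\phi):=\cZ_L^{-1}\exp\Big(-\int_{\T_L}V(\phi)\,\dd x\Big)\dd\cg_L(\phi),
\qquad V(z):=(\kappa-1)|z|^2+\tfrac12|z|^4.
\end{equation}
Equation \eqref{eq:NLS} is globally well-posed in $L^2(\T_L)$ and preserves $\mu_L$ \cite{B93,B94}. The value of $\kappa$ plays no role here, since the mass is conserved. We denote by $u_L$ the solution whose initial data has law $\mu_L$. As $L\to\infty$, it converges in law to a solution $u_\infty$ on $\R\times\R$. For positive mass this is Bourgain's dynamics, and we include a proof for all $\kappa$ in Proposition \ref{prop:limit}.

We compare the two models through couplings in the sense of Golse, Mouhot, and Paul \cite{GMP16,GP17}. Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert--Schmidt norm and inner product of operators on Fock space. Inner products are antilinear in the first argument.

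\begin{definition}[Couplings]
A \emph{random root} of $\Gamma$ is a random Hilbert--Schmidt operator $\Omega$ with $\|\Omega\|=1$ and $\E[\Omega\Omega^*]=\Gamma$. A \emph{coupling} is a pair $(\phi,\Omega)$, defined on a common probability space, such that $\Law(\phi)=\mu_L$ and $\Omega$ is a random root of $\Gamma$.
\end{definition}

Thus a coupling decomposes $\Gamma$ into states $\Omega\Omega^*$ and attaches a classical field to each of them.

\begin{theorem}[Dynamics]\label{thm:dynamics}
For every $\kappa\in\R$, there exist $C\geq1$ and $c,\hbar_0>0$ with the following property. Let $0<\hbar\leq\hbar_0$, let $L\geq10$, and set
\begin{equation*}
\ell:=\log(1/\hbar),\qquad \delta_\hbar(t):=C\hbar^{1/2}\ell^3\exp\big(C\ell^{2/3}|t|\big).
\end{equation*}
Then there is a coupling $(\phi,\Omega)$ such that the solution $u_L$ of \eqref{eq:NLS} with $u_L(0)=\phi$ satisfies
\begin{align}
\E\big\|\big(\psi(t,x)-u_L(t,x)\big)\Omega\big\|^2&\leq\delta_\hbar(t),\label{eq:main-field}\\
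\E\Big\|\Big(\rho(t,\chi)-\int\chi|u_L(t)|^2\dd x\Big)\Omega\Big\|^2&\leq\delta_\hbar(t)\label{eq:main-density}
\end{align}
for all $t\in\R$, all $x\in\T_L$, and all measurable $\chi\colon\T_L\to[-1,1]$ supported in an interval of length one. Conversely, for every coupling and every $t\in\R$, the average over $x$ of the left-hand side of \eqref{eq:main-field} is at least $c\hbar^{1/2}$.
\end{theorem}

None of the constants depends on $L$, and $\delta_\hbar(t)=\hbar^{1/2-o(1)}$ as long as $|t|=o(\ell^{1/3})$. To state the consequence for correlation functions, let $f_1,\dots,f_n$ and $\chi_1,\chi_2$ be bounded and compactly supported, with $\chi_1,\chi_2$ real. We consider the quantum and classical quantities
\begin{alignat}{2}
&\Tr\Big(\Gamma\prod_{j=1}^n e^{i(\psi(t_j,f_j)+\psi(t_j,f_j)^*)}\Big)
&\qquad\text{and}\qquad&\E\prod_{j=1}^n e^{2i\Re\int\overline{f_j}u(t_j)\dd x},\label{eq:corr-1}\\
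&\Tr\big(\Gamma\psi(t_1,x_1)^*\psi(t_2,x_2)\big)
&\qquad\text{and}\qquad&\E\big[\overline{u(t_1,x_1)}u(t_2,x_2)\big],\label{eq:corr-2}\\
&\Tr\big(\Gamma\rho(t_1,\chi_1)\rho(t_2,\chi_2)\big)
&\qquad\text{and}\qquad&\E\prod_{j=1}^2\int\chi_j|u(t_j)|^2\dd x,\label{eq:corr-3}
\end{alignat}
where $\Tr(\Gamma A^*B)$ stands for $\langle A\Gamma^{1/2},B\Gamma^{1/2}\rangle$.

\begin{corollary}[Correlation functions]\label{cor:correlations}
Assume that the test functions are supported in $[-L/2,L/2]$, that all times lie in $[-T,T]$, and that $\delta_\hbar(T)\leq1$. In each of \eqref{eq:corr-1}--\eqref{eq:corr-3}, the quantum quantity differs from the classical one with $u=u_L$ by at most $C'\delta_\hbar(T)^{1/2}$. The constant $C'$ depends only on $\kappa$ and the test functions. In particular, if $\hbar\to0$ and $L\to\infty$ at arbitrary relative speeds, then the quantum quantities converge to the classical ones with $u=u_\infty$.
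\end{corollary}

This covers the physical order of limits, in which the thermodynamic limit is taken first.

Let us outline the proof of Theorem \ref{thm:dynamics}. Let $D(t)$ be the spatial average of the left-hand side of \eqref{eq:main-field}. The kinetic energy does not contribute to $D'(t)$. We split the contribution of the interaction according to whether $|u_L|^2\leq M$. Since $\Gamma$ and $\mu_L$ are both invariant, the error terms can be estimated in equilibrium. Up to logarithmic factors in the second term, the outcome is
\begin{equation}\label{eq:heuristic}
|D'(t)|\lesssim MD(t)+\hbar^{1/2}+\hbar^{-C}e^{-cM^{3/2}}.
\end{equation}
We then choose $M\sim\ell^{2/3}$ and apply Gronwall's inequality. The balance between a logarithmic growth rate and a polynomially small error was used by Bourgain \cite{B00} to compare two classical solutions. The idea of lowering the rate by means of the non-Gaussian tails of $\mu_L$, which is responsible for the exponent $2/3$, is due to Bringmann and Staffilani \cite{BS25}.

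In the quantum problem, most of the work lies in the equilibrium estimates. We have to control the singular operator $\psi(x)^2$, and we need a coupling for which $D(0)$ is small. The second theorem provides this coupling. In its statement, $Z_0:=\Tr e^{-H_0}$ and $H_0:=\int\psi^*(1-\Delta)\psi\,\dd x$.

\begin{theorem}[Gibbs states]\label{thm:states}
For every $\kappa\in\R$, there exist $C\geq1$ and $\hbar_0>0$ such that, for all $0<\hbar\leq\hbar_0$ and $L\geq10$,
\begin{equation}\label{eq:free-energy}
L^{-1}\big|\log(Z/Z_0)-\log\cZ_L\big|\leq C\hbar^{1/2}\ell.
\end{equation}
Moreover, there is a translation-invariant coupling $(\phi,\Omega)$ such that, for all $x\in\T_L$,
\begin{equation}\label{eq:initial}
\E\big\|(\psi(x)-\phi(x))\Omega\big\|^2\leq C\hbar^{1/2}\ell^2.
\end{equation}
\end{theorem}

\begin{remark}
In a fixed volume, convergence of the free energy yields convergence of the states through Pinsker's inequality. Here the error in the free energy is proportional to $L$, so Pinsker's inequality gives nothing. We replace it by Talagrand's inequality, both sides of which are extensive.
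\end{remark}

\subsection{Further comments}

First, the free energy estimates build on the variational method of \cite{LNR15,LNR21}, in which quantum relative entropies are bounded from below through lower symbols. For the upper bound we use a superposition of coherent states; upper symbols are used systematically by Liang \cite{L26}. The contact interaction is handled by testing $\psi(x)^2$ against a bounded anti-Wick operator (Lemma \ref{lem:lower}). This step needs no moment bounds for $\Gamma$, which is why the sign of $\kappa$ does not matter. The integrability of the two models is never used.

Second, our decomposition of $\Gamma$ uses operators of the form $\Gamma^{1/2}B\Gamma^{1/2}$, and its cost is bounded by a double commutator. The same device appears in \cite{NZZ26}, based on \cite[Theorem 7.2]{LNR21}. Its relation to transport costs is discussed in \cite{DT21}.

Third, we do not claim that the rate $\hbar^{1/4-o(1)}$ in Corollary \ref{cor:correlations} or the time scale $\ell^{1/3}$ is optimal. We treat products of any number of Weyl operators, but only two-point functions of unbounded observables. In a fixed volume and for regular potentials, longer products of polynomial observables are covered by \cite{FKSS19,NZZ26}.

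\section{Preliminaries}\label{sec:prelim}

This section collects facts about entropy (Subsection \ref{sec:entropy}) and Fock space (Subsection \ref{sec:fock}). Unless indicated otherwise, constants depend only on $\kappa$, and $\hbar$ is sufficiently small. We write $\Ex$ for the expectation combined with the average over $x\in\T_L$. Frequencies $k$ range over $2\pi L^{-1}\Z$, the functions $e_k:=L^{-1/2}e^{ikx}$ form the Fourier basis, and $\langle k\rangle^2:=1+k^2$. The sharp projections onto $|k|\leq K$ and $|k|>K$ are $P_{\leq K}$ and $P_{>K}$. We divide $\T_L$ into $\lfloor L\rfloor$ closed intervals of equal length $r_0\in[1,2]$, which we call \emph{cells}.

\subsection{Entropy}\label{sec:entropy}

For a probability measure $\nu$ and a finite measure $m$, let $\cH(\nu|m):=\int\log(\dd\nu/\dd m)\,\dd\nu$. This quantity is convex in $\nu$, does not increase when both measures are pushed forward by the same map, and satisfies
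\begin{equation}\label{eq:entropy-ineq}
\int Y\dd\nu\leq\cH(\nu|m)+\log\int e^Y\dd m.
\end{equation}
For density matrices, let $\cH(\Gamma_1|\Gamma_2):=\Tr\Gamma_1(\log\Gamma_1-\log\Gamma_2)$. We use two cases of the monotonicity of relative entropy \cite{OP93}. It does not increase when two states are replaced by the laws of the same measurement, or when two probability measures are replaced by the corresponding mixtures of a fixed family of states.

Let $\cN:=\rho(1)$, $\cW:=\frac12\int\psi^*\psi^*\psi\psi\,\dd x$, and $\cV:=(\kappa-1)\cN+\cW$, so that $H=H_0+\cV$. With $\Gamma_0:=Z_0^{-1}e^{-H_0}$, the Gibbs variational principle reads
\begin{equation}\label{eq:variational}
-\log(Z/Z_0)=\cH(\Gamma|\Gamma_0)+\Tr(\cV\Gamma)\leq\cH(\Gamma'|\Gamma_0)+\Tr(\cV\Gamma')
\end{equation}
for every state $\Gamma'$ in which $H_0$ and $\cW$ have finite expectation.

\subsection{Fock space}\label{sec:fock}

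For an $n$-particle function $\Psi\in H^1$, we have $\psi(x)\Psi=\sqrt{\hbar n}\,\Psi(x,\cdot)$ and $\psi(x)^2\Psi=\hbar\sqrt{n(n-1)}\,\Psi(x,x,\cdot)$. The latter is an $L^2$-function of $x$ by the trace theorem. Let $\psi_k:=\psi(e_k)$. For smooth $f$, the commutation relations give
\begin{equation}\label{eq:commutators}
[\psi(f),H]=\hbar\psi\big((\kappa-\Delta)f\big)+\hbar\int\overline f\psi^*\psi^2\dd x,
\qquad
[\psi_k,[H,\psi_k^*]]=\hbar^2\big(k^2+\kappa+2L^{-1}\cN\big).
\end{equation}
These are identities of quadratic forms on $H^1$-vectors with finitely many particles. They can be checked with a smooth potential in place of $\delta$, after which the trace theorem allows one to pass to the limit. For an interval $I$, we write $\rho(I):=\rho(\ind_I)$.

\begin{lemma}[Superstability]\label{lem:superstability}
As quadratic forms, $\sum_I\rho(I)^2\lesssim\hbar H_0+\cW$, where the sum is over all cells.
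\end{lemma}

\begin{proof}
We divide by $\hbar^2$ and split the configuration space according to the cells that contain the particles. Cells with one particle are controlled by the mass term in $H_0$. It remains to show, for $n\geq2$ and $\Psi\in H^1(I^n)$, that
\begin{equation}\label{eq:superstability}
n^2\int|\Psi|^2\lesssim\sum_j\int|\partial_j\Psi|^2+\sum_{i<j}\int\delta(x_i-x_j)|\Psi|^2.
\end{equation}
If $J$ is an interval of length $r\leq2$ and $\Phi\in H^1(J^2)$, the fundamental theorem of calculus yields
\begin{equation}\label{eq:two-body}
\int_{J^2}|\Phi|^2\leq4r\Big(\int_J|\Phi(y,y)|^2\dd y+\int_{J^2}|\partial_1\Phi|^2\Big).
\end{equation}
Divide $I$ into $\lfloor n/2\rfloor$ intervals of equal length $r\leq6/n$. For each assignment of the particles to these intervals, at most one particle per interval is left over when we form disjoint pairs inside the intervals. There are thus at least $n/4$ pairs. Summing \eqref{eq:two-body} over the pairs, and then over the assignments, gives \eqref{eq:superstability}.
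\end{proof}

The lemma implies that $\cN^2\lesssim L(H_0+\cW)$, and hence that $H\geq\frac12(H_0+\cW)-C_L$. Therefore $e^{-sH}$ is trace class for all $s>0$, and $\Tr(\cN H_0\Gamma)<\infty$. We set
\begin{equation}\label{eq:N-eta}
N:=\hbar^{-1/2}\qquad\text{and}\qquad\eta:=\hbar L^{-1}\Tr(H_0\Gamma)+\hbar^{1/2}.
\end{equation}
We will see in Proposition \ref{prop:equilibrium} that $\eta\lesssim\hbar^{1/2}$. Let $\psi_{\leq K}:=P_{\leq K}\psi$ and $\psi_{>K}:=P_{>K}\psi$. If $\Omega$ is a random root of $\Gamma$ and $A$ is deterministic, then $\E\|A\Omega\|^2=\|A\Gamma^{1/2}\|^2$. In particular,
\begin{equation}\label{eq:high}
\Ex\|\psi_{>K}\Omega\|^2\leq(N/K)^2\eta.
\end{equation}

Next, we recall the anti-Wick calculus \cite{B72}. For $v\in L^2(\T_L)$, let $\xi(v)$ be the normalized coherent state with $\psi(x)\xi(v)=v(x)\xi(v)$. Fock space is the tensor product of the Fock spaces over $P_{\leq N}L^2$ and $P_{>N}L^2$. If $n$ is the dimension of $P_{\leq N}L^2$, the operators
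\begin{equation*}
\Pi(v):=(\pi\hbar)^{-n}|\xi(v)\rangle\langle\xi(v)|\otimes1,\qquad v\in P_{\leq N}L^2,
\end{equation*}
satisfy $\int\Pi(v)\dd v=1$. By Cauchy--Schwarz,
\begin{equation}\label{eq:AW-CS}
\Big\|\int F(v)\Pi(v)\Omega\,\dd v\Big\|^2\leq\int|F(v)|^2\langle\Omega,\Pi(v)\Omega\rangle\dd v.
\end{equation}
For smooth $G\colon\C\to\C$ whose derivatives grow at most polynomially, let $T_G(x):=\int G(v(x))\Pi(v)\dd v$. This operator commutes with $\psi_{>N}$ and $\psi_{>N}^*$. With $\sigma:=[\psi_{\leq N}(x),\psi_{\leq N}^*(x)]=\hbar n/L\lesssim\hbar^{1/2}$ and $w\in\C$, we have
\begin{equation}\label{eq:AW}
\begin{gathered}
T_G^*=T_{\overline G},\qquad T_z=\psi_{\leq N},\qquad T_G\psi_{\leq N}=T_{zG-\sigma\partial_{\overline z}G},\\
T_{|z-w|^2}=(\psi_{\leq N}-w)^*(\psi_{\leq N}-w)+\sigma.
\end{gathered}
\end{equation}
The third identity follows from $\psi_{\leq N}T_G=T_{zG}$ and $[\psi_{\leq N},T_G]=\sigma T_{\partial_{\overline z}G}$.

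Since $\psi^*(x)$ is not an operator, expectations of $\psi(x)^2$ cannot be bounded by a direct application of Cauchy--Schwarz. The following lemma is our substitute.

\begin{lemma}[Pair estimates]\label{lem:pair}
Let $\Omega$ be a random root of $\Gamma$, let $G$ be bounded, and let $w$ be a random field with $\Ex|w|^2<\infty$. Then
\begin{align}
\Ex\big|\langle\Omega,T_G\psi_{>N}^2\Omega\rangle\big|&\lesssim\|G\|_{L^\infty}\eta,\label{eq:pair-1}\\
\Ex\big|\langle\Omega,(\psi-w)^2\Omega\rangle\big|&\lesssim\Ex\|(\psi-w)\Omega\|^2+\eta.\label{eq:pair-2}
\end{align}
\end{lemma}

\begin{proof}
We start with \eqref{eq:pair-2}. Let $K_j:=2^jN$, $A_j:=\psi_{\leq K_j}-w$, and $d:=\Ex\|(\psi-w)\Omega\|^2$. From \eqref{eq:high} and $[A_j,A_j^*]\lesssim\hbar K_j\leq2^j\eta$, we obtain $\Ex\|A_j\Omega\|^2\leq\Ex\|A_j^*\Omega\|^2\lesssim d+2^j\eta$. Hence $\Ex|\langle\Omega,A_0^2\Omega\rangle|\lesssim d+\eta$. Since
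\begin{equation*}
A_{j+1}^2-A_j^2=(A_{j+1}+A_j)(\psi_{\leq K_{j+1}}-\psi_{\leq K_j}),
\end{equation*}
we also obtain
\begin{equation*}
\Ex\big|\langle\Omega,(A_{j+1}^2-A_j^2)\Omega\rangle\big|\lesssim(d+2^j\eta)^{1/2}2^{-j}\eta^{1/2}.
\end{equation*}
The sum over $j\geq0$ is $\lesssim d+\eta$. By the trace theorem, $\int\|\psi_{\leq K}^2\Omega\|^2\dd x\lesssim\langle\Omega,\cN H_0\Omega\rangle$ uniformly in $K$, and $\psi_{\leq K}^2\Omega\to\psi^2\Omega$ in $L^2_x$. As $\Tr(\cN H_0\Gamma)<\infty$, we may let $j\to\infty$, and \eqref{eq:pair-2} follows.

For \eqref{eq:pair-1}, we repeat the argument with $A_j:=\psi_{\leq K_j}-\psi_{\leq N}$ and $d:=0$. The operator $T_G$ commutes with $A_j$ and $A_j^*$, and its operator norm is at most $\|G\|_{L^\infty}$.
\end{proof}

\section{The classical Gibbs measure}\label{sec:measure}

This section is purely classical. Subsection \ref{sec:transfer} contains tail and regularity estimates for $\mu_L$. In Subsection \ref{sec:stability}, we show that a measure with almost minimal free energy is close to $\mu_L$, even if the free energy is computed with a truncated potential. The limit $L\to\infty$ is taken in Subsection \ref{sec:limit}.

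\subsection{The transfer operator}\label{sec:transfer}

Let $\sK_r(z,z')$ be the heat kernel of $-\frac14\Delta+|z|^2+V(z)$ on $L^2(\C)$. We use the same symbol for the corresponding operator. By the Feynman--Kac formula \cite{S05}, $\mu_L$ is a Markov field. Its values at cyclically ordered points with gaps $r_1,\dots,r_n$ have the density $(\Tr\sK_L)^{-1}\prod_j\sK_{r_j}(z_j,z_{j+1})$, where $z_{n+1}=z_1$. Given the field outside an interval $J$, with boundary values $z,z'$, the law inside $J$ is
\begin{equation*}
\dd\mu_J^{z,z'}\propto\exp\Big(-\int_JV(\phi)\dd x\Big)\dd\cg_J^{z,z'}.
\end{equation*}
Here $\cg_J^{z,z'}$ is the Gaussian bridge. Its covariance is the inverse of $1-\Delta$ with Dirichlet conditions, and its mean is bounded by $\max(|z|,|z'|)$.

The operator $-\frac14\Delta+|z|^2+V$ has a simple lowest eigenvalue $E_0$ and a normalized ground state $h>0$, which satisfies $h(z)\lesssim e^{-c|z|^3}$ \cite{C78}. Since the potential grows like $|z|^4$, the semigroup is intrinsically ultracontractive \cite[Section 6]{DS84}, that is, $\sK_r(z,z')\lesssim_rh(z)h(z')$. Together with the spectral gap, this gives
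\begin{equation}\label{eq:IU}
\sK_r(z,z')=e^{-rE_0}h(z)h(z')\big(1+O(e^{-cr})\big)\qquad\text{uniformly in }r\geq1\text{ and }z,z'\in\C.
\end{equation}

\begin{lemma}[Tails and increments]\label{lem:tails}
There are $c_*,C_*>0$ such that, for $L\geq10$, $\Law(\phi)=\mu_L$, $x,y\in\R$, and $p\geq1$,
\begin{equation}\label{eq:tails}
\E\exp\big(c_*|\phi(x)|^3\big)\leq C_*\qquad\text{and}\qquad\E|\phi(x)-\phi(y)|^p\lesssim_p|x-y|^{p/2}.
\end{equation}
If $|x-y|\leq1$, then also $\E|\phi(x)-\phi(y)|^2\gtrsim|x-y|$.
\end{lemma}

For positive mass, the first bound is the one-point case of the growth estimate in \cite{BS25}.

\begin{proof}
Consider the Brownian motion with generator $\frac14\Delta$ whose starting point is distributed according to Lebesgue measure. With respect to it, the law of $\phi|_{[0,1]}$ has the density
\begin{equation*}
(\Tr\sK_L)^{-1}\sK_{L-1}\big(\phi(1),\phi(0)\big)\exp\Big(-\int_0^1\big(|\phi|^2+V(\phi)\big)\dd x\Big)\lesssim h(\phi(0)).
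\end{equation*}
By translation invariance, this proves \eqref{eq:tails}; for $|x-y|>1$ the second bound follows from the first. It also shows that $\bP(|\phi(y)-\phi(0)|^2\leq\varepsilon y)\lesssim\varepsilon$ for $0<y\leq1$, which gives the lower bound.
\end{proof}

\subsection{Stability of the variational principle}\label{sec:stability}

Let $W_2$ be the quadratic Wasserstein distance associated with the norm of $L^2(\T_L)$. The next result is proven in Appendix \ref{sec:talagrand}.

\begin{proposition}[Talagrand inequality]\label{prop:talagrand}
For all $L\geq10$ and all probability measures $\nu$ on $L^2(\T_L)$, we have $W_2(\nu,\mu_L)^2\lesssim\cH(\nu|\mu_L)$.
\end{proposition}

The quantum interaction will only control a truncation of $V$. Fix a smooth function $\theta\colon[0,\infty)\to(0,1]$ such that $\theta=1$ on $[0,1]$, $\theta\geq\frac12$ on $[1,2]$, and $\theta(s)=1/s$ for $s\geq2$. Define
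\begin{equation}\label{eq:truncation}
f_\Lambda(z):=z^2\theta(|z|^2/\Lambda)\qquad\text{and}\qquad V_\Lambda(z):=V(z)-\tfrac12|z^2-f_\Lambda(z)|^2.
\end{equation}
Then $V_\Lambda\leq V$, with equality for $|z|^2\leq\Lambda$, and $V_\Lambda\geq(\kappa-1)|z|^2+\frac14\min(|z|^4,\Lambda|z|^2)$. For $|z|^2\geq2\Lambda$, the function $V_\Lambda$ is quadratic. If $\Lambda\geq\Lambda_0(\kappa)$, it follows by scaling that
\begin{equation}\label{eq:truncation-bounds}
|D^jf_\Lambda|\lesssim\Lambda(\Lambda^{1/2}+|z|)^{-j}\quad(0\leq j\leq2),\qquad|D^2V_\Lambda|\lesssim\Lambda,\qquad V_\Lambda\geq|z|^2-C.
\end{equation}
The truncated excess free energy of a probability measure $\nu$ is
\begin{equation*}
\cF_\Lambda(\nu):=\cH(\nu|\cg_L)+\iint V_\Lambda(w)\,\dd x\,\dd\nu(w)+\log\cZ_L.
\end{equation*}

\begin{proposition}[Stability]\label{prop:stability}
Let $\Lambda\geq\Lambda_0$, $L\geq10$, and $\cH(\nu|\cg_L)<\infty$. Then
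\begin{equation*}
W_2(\nu,\mu_L)^2\leq C\Lambda\big(\cF_\Lambda(\nu)+CLe^{-c\Lambda}\big).
\end{equation*}
In particular, $\cF_\Lambda(\nu)\geq-CLe^{-c\Lambda}$.
\end{proposition}

\begin{proof}
Let $\dd m:=\cZ_L^{-1}\exp(-\int V_\Lambda)\dd\cg_L$, so that $\cF_\Lambda(\nu)=\cH(\nu|m)$. Let $w$ have law $\nu$. We call a cell $I$ \emph{bad} if $\sup_I|w|^2>\Lambda$, and we denote the set of bad cells by $B(w)$. The plan is to resample $w$ on the bad cells. This produces a field to which Proposition \ref{prop:talagrand} applies.

\smallskip
\emph{Step 1: Bad cells are rare.} For a small constant $c_0>0$, let
\begin{equation*}
Y(w):=\sum_{I\in B(w)}\Big(c_0\Lambda+\int_I|w|^2\dd x\Big).
\end{equation*}
Let $\sK^0_r$ be the heat kernel of $-\frac14\Delta+|z|^2$. In the integral $\int e^Y\dd m$, we fix the values of the field at the endpoints of the cells. On a good cell we have $V_\Lambda=V$. On a bad cell, the weight is at most $Ce^{c_0\Lambda}$ by \eqref{eq:truncation-bounds}. With $n=\lfloor L\rfloor$, it follows that
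\begin{equation*}
\int e^Y\dd m\leq\frac{\Tr(\sK_{r_0}+S)^n}{\Tr\sK_{r_0}^n},\qquad
S(z,z'):=Ce^{c_0\Lambda}\sK^0_{r_0}(z,z')\,\cg_I^{z,z'}(I\text{ is bad}).
\end{equation*}
The kernel $S$ is symmetric. Gluing two cells into a circle and using Fernique's theorem, we find that its Hilbert--Schmidt norm satisfies
\begin{equation*}
\|S\|_{\mathfrak S^2}^2\lesssim e^{2c_0\Lambda}\cg_{2r_0}\big(\|w\|_{L^\infty}^2>\Lambda\big)\lesssim e^{-2c_0\Lambda}
\end{equation*}
if $c_0$ is small. In the Schatten class $\mathfrak S^n$, we have $\|S\|_{\mathfrak S^n}\leq\|S\|_{\mathfrak S^2}$ and $\|\sK_{r_0}\|_{\mathfrak S^n}\geq e^{-r_0E_0}$. The triangle inequality therefore gives $\log\int e^Y\dd m\lesssim Le^{-c_0\Lambda}$. By \eqref{eq:entropy-ineq},
\begin{equation}\label{eq:delta}
\E Y(w)+Le^{-c_0\Lambda}\leq\cF_\Lambda(\nu)+CLe^{-c_0\Lambda}=:\delta.
\end{equation}

\emph{Step 2: Conditioning on the bad cells.} Let $p_B:=\bP(B(w)=B)$, and let $\nu_B$ be the law of $w$ conditioned on $B(w)=B$. We apply \eqref{eq:entropy-ineq} to the counting measure and the function $-c_0\Lambda\#B$. This gives
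\begin{equation*}
-\sum_Bp_B\log p_B\leq c_0\Lambda\,\E\#B(w)+n\log(1+e^{-c_0\Lambda})\leq\delta.
\end{equation*}
The measures $\nu_B$ are mutually singular, and hence
\begin{equation}\label{eq:conditioned}
\sum_Bp_B\cH(\nu_B|m)=\cH(\nu|m)-\sum_Bp_B\log p_B\leq2\delta.
\end{equation}

\emph{Step 3: Resampling.} Let $w'$ agree with $w$ on the good cells. On each component $J$ of the union of the bad cells, draw $w'$ independently from $\mu_J^{z,z'}$, where $z,z'$ are the boundary values of $w$. If all cells are bad, then $J=\T_L$, and we read $\mu_J^{z,z'}$ and $\cg_J^{z,z'}$ as $\mu_L$ and $\cg_L$. In all other cases, the endpoints of $J$ lie in good cells, so that $|z|^2,|z'|^2\leq\Lambda$. Jensen's inequality and \eqref{eq:truncation-bounds} yield
\begin{equation}\label{eq:bridge}
\int e^{-\int_JV}\dd\cg_J^{z,z'}\geq e^{-C\Lambda^2|J|}
\qquad\text{and}\qquad
\int e^{\int_J(|\phi|^2-V_\Lambda)}\dd\cg_J^{z,z'}\leq e^{C|J|}.
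\end{equation}
Since $V\geq V_\Lambda$, another application of Jensen's inequality shows that the conditional expectation of $\int_J|w'|^2$ is $\lesssim\Lambda^2|J|$. Using \eqref{eq:delta}, we conclude that
\begin{equation}\label{eq:resampling-cost}
\E\|w-w'\|_{L^2}^2\lesssim\E Y(w)+\Lambda^2\E\#B(w)\lesssim\Lambda\delta.
\end{equation}

Let $\nu_B'$ be the law of $w'$ conditioned on $B(w)=B$. We use the superscript ``out'' for marginals on the cells outside $B$. By \eqref{eq:bridge}, and because $V_\Lambda=V$ on good cells, we have $\dd m^{\mathrm{out}}/\dd\mu_L^{\mathrm{out}}\leq e^{C\Lambda^2\#B}$ almost surely under $\nu_B^{\mathrm{out}}$. The measures $\nu_B'$ and $\mu_L$ have the same conditional law inside $B$, so that
\begin{equation*}
\cH(\nu_B'|\mu_L)=\cH(\nu_B^{\mathrm{out}}|\mu_L^{\mathrm{out}})\leq\cH(\nu_B^{\mathrm{out}}|m^{\mathrm{out}})+C\Lambda^2\#B\leq\cH(\nu_B|m)+C\Lambda^2\#B.
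\end{equation*}
By convexity, \eqref{eq:delta}, and \eqref{eq:conditioned}, we obtain $\cH(\Law(w')|\mu_L)\lesssim\Lambda\delta$. The claim follows from Proposition \ref{prop:talagrand}, \eqref{eq:resampling-cost}, and the triangle inequality.
\end{proof}

\subsection{The infinite-volume limit}\label{sec:limit}

The results of \cite{B00,BS25} are stated for a convex potential. To cover all $\kappa$, we give a mean-square version of their argument. Fix a smooth probability density $\zeta$ supported in $[-1,1]$, and let $\zeta_R:=R\zeta(R\,\cdot)$. By invariance and Lemma \ref{lem:tails}, we have at every $(t,x)$ and for all $R\geq1$ that
\begin{equation}\label{eq:mollifier}
\|u_L-\zeta_R*u_L\|_{L^p(\bP)}\lesssim_pR^{-1/2},\qquad\|\partial_x^j\zeta_R*u_L\|_{L^p(\bP)}\lesssim_pR^{j-1/2}\quad(j=1,2).
\end{equation}

\begin{proposition}\label{prop:limit}
As $L\to\infty$, the solution $u_L$ converges in law, in the topology of locally uniform convergence on $\R\times\R$. The limit $u_\infty$ solves \eqref{eq:NLS} in the sense of distributions, and its law is invariant under space-time translations.
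\end{proposition}

\begin{proof}
By \eqref{eq:NLS} and \eqref{eq:mollifier}, we have $\|\partial_t\zeta_R*u_L\|_{L^p(\bP)}\lesssim_pR^{3/2}$. Choosing $R=|t-s|^{-1/2}$ gives $\|u_L(t,x)-u_L(s,x)\|_{L^p(\bP)}\lesssim_p|t-s|^{1/4}$ for $|t-s|\leq1$. Together with \eqref{eq:tails} and Kolmogorov's criterion, this proves tightness. Every limit point is a stationary solution of \eqref{eq:NLS}, so it remains to show that there is only one limit point.

Let $L'\geq L$. By \eqref{eq:IU}, the marginals of $\mu_L$ and $\mu_{L'}$ on $[-L/4,L/4]$ are at total variation distance $O(e^{-cL})$. We couple the initial data so that they agree on this interval with probability $1-O(e^{-cL})$. Let $R:=L^{1/2}$, $w:=u_L-u_{L'}$, and $\omega(x):=(2R)^{-1}e^{-|x|/R}$, and define
\begin{equation*}
d(t):=\E\int_\R|\zeta_R*w(t)|^2\omega\,\dd x.
\end{equation*}
Then $d(0)\lesssim R^{-1}$. After an integration by parts, $|\omega'|\leq R^{-1}\omega$ and \eqref{eq:mollifier} show that the linear terms of \eqref{eq:NLS} contribute $O(R^{-1/2}d^{1/2})$ to $d'$. For the nonlinear term, we use
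\begin{equation*}
\big||u_L|^2u_L-|u_{L'}|^2u_{L'}\big|\lesssim M|w|+\sum_{u=u_L,u_{L'}}|u|^3\ind_{|u|^2>M}
\end{equation*}
with $M=C(\log R)^{2/3}$. By \eqref{eq:tails} and \eqref{eq:mollifier}, the right-hand side has norm $\lesssim M(d^{1/2}+R^{-1/2})$ in $L^2(\bP\otimes\omega\,\dd x)$. Convolution with $\zeta_R$ is uniformly bounded on this space. Hence $|d'|\lesssim M(d+R^{-1})$, and
\begin{equation*}
\E\int_\R|w(t)|^2\omega\,\dd x\lesssim R^{-1}\exp\big(C|t|(\log R)^{2/3}\big)\longrightarrow0\qquad\text{as }L\to\infty.
\end{equation*}
Let $F$ be a bounded Lipschitz function of finitely many values $u(t_j,x_j)$. The expectations $\E F(u_L)$ and $\E F(u_{L'})$ are unchanged if all $x_j$ are shifted by the same $x$. Averaging over $x$ with the weight $\omega$, we conclude that $\E F(u_L)-\E F(u_{L'})\to0$.
\end{proof}

\section{The quantum Gibbs state}\label{sec:state}

We now prove Theorem \ref{thm:states}. The free energy is bounded from above in Subsection \ref{sec:upper} and from below in Subsection \ref{sec:lower}. The two bounds are combined with Proposition \ref{prop:stability} in Subsection \ref{sec:coupling}.

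\subsection{The upper bound}\label{sec:upper}

\begin{lemma}\label{lem:upper}
We have $-\log(Z/Z_0)\leq-\log\cZ_L+CL\hbar^{1/2}$.
\end{lemma}

\begin{proof}
Let $b$ be the Fourier multiplier with symbol $b_k:=\big(\hbar\langle k\rangle^2/(e^{\hbar\langle k\rangle^2}-1)\big)^{1/2}$. The thermal state of a single mode is a Gaussian mixture of coherent states, and $\Tr(\psi_k^*\psi_k\Gamma_0)=b_k^2\langle k\rangle^{-2}$. Therefore $\Gamma_0=\int|\xi(b\phi)\rangle\langle\xi(b\phi)|\dd\cg_L(\phi)$. Let $\Gamma'$ be the same mixture with $\mu_L$ in place of $\cg_L$. Then $\cH(\Gamma'|\Gamma_0)\leq\cH(\mu_L|\cg_L)$. If $\phi$ has law $\mu_L$, then \eqref{eq:variational} and \eqref{eq:mu} give
\begin{equation*}
-\log(Z/Z_0)\leq\cH(\mu_L|\cg_L)+L\,\E V(b\phi(0))=-\log\cZ_L+L\,\E\big[V(b\phi(0))-V(\phi(0))\big].
\end{equation*}
As a function of $\hbar^{1/2}k$, the symbol of $b$ is even and bounded in the Schwartz class. Hence $b\phi=p*\phi$, where $p\colon\R\to\R$ is even, $\int p=1+O(\hbar)$, and $\int|y|^s|p(y)|\dd y\lesssim\hbar^{s/2}$ for $0\leq s\leq1$. Lemma \ref{lem:tails} then gives $\|b\phi(0)-\phi(0)\|_{L^4(\bP)}\lesssim\hbar^{1/4}$. By Taylor's formula,
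\begin{equation*}
\E\big[V(b\phi(0))-V(\phi(0))\big]=\int p(y)\,\E\big[DV(\phi(0))\cdot(\phi(y)-\phi(0))\big]\dd y+O(\hbar^{1/2}).
\end{equation*}
Since $p$ is even and $\mu_L$ is translation invariant, the integral equals
\begin{equation*}
-\frac12\int p(y)\,\E\Big[\big(DV(\phi(y))-DV(\phi(0))\big)\cdot\big(\phi(y)-\phi(0)\big)\Big]\dd y.
\end{equation*}
The expectation is $O(|y|)$ by Lemma \ref{lem:tails}, so this term is also $O(\hbar^{1/2})$.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

From now on, $v$ is a random element of $P_{\leq N}L^2$ with density $\Tr(\Pi(v)\Gamma)$. Its law is the lower symbol of $\Gamma$. Its Fourier coefficients satisfy $\E|v_k|^2=\Tr(\psi_k^*\psi_k\Gamma)+\hbar$, and hence
\begin{equation}\label{eq:v-H1}
\hbar\,\Ex\big(|v|^2+|\partial_xv|^2\big)\leq\hbar L^{-1}\Tr(H_0\Gamma)+\hbar\sigma(1+N^2)\lesssim\eta.
\end{equation}
The quantity
\begin{equation*}
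R_\Lambda:=\Ex\big\|(\psi^2-T_{f_\Lambda})\Gamma^{1/2}\big\|^2
\end{equation*}
measures the distance between $\psi(x)^2$ and a bounded function of the low frequencies. It appears as a positive remainder in the next lemma.

\begin{lemma}\label{lem:lower}
There is a random field $w$, defined on the same probability space as $v$, such that
\begin{equation}\label{eq:lower-1}
\Ex|w-v|^2\lesssim\eta,\qquad\cH(\Law(w)|\cg_L)\leq\cH(\Gamma|\Gamma_0),
\end{equation}
and, for all $\Lambda\geq\Lambda_0$,
\begin{equation}\label{eq:lower-2}
\Ex V_\Lambda(w)+\tfrac12R_\Lambda\leq L^{-1}\Tr(\cV\Gamma)+C\Lambda\eta.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: The interaction.} Let $\Omega:=\Gamma^{1/2}$ and $f:=f_\Lambda$. Expanding the square in $R_\Lambda$ and using \eqref{eq:AW-CS}, we obtain
\begin{equation}\label{eq:square}
2L^{-1}\Tr(\cW\Gamma)=\Ex\|\psi^2\Omega\|^2\geq R_\Lambda+2\Re\Ex\langle\Omega,T_{\overline f}\psi^2\Omega\rangle-\Ex|f(v)|^2.
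\end{equation}
We insert $\psi^2=\psi_{\leq N}^2+2\psi_{\leq N}\psi_{>N}+\psi_{>N}^2$ into the middle term. By \eqref{eq:AW}, the operator $T_{\overline f}\psi_{\leq N}^2$ has the symbol $(z-\sigma\partial_{\overline z})^2\overline f$, which equals $z^2\overline f+O(\sigma\Lambda)$ by \eqref{eq:truncation-bounds}. Thus
\begin{equation*}
\Ex\langle\Omega,T_{\overline f}\psi_{\leq N}^2\Omega\rangle=\Ex\big[v^2\overline{f(v)}\big]+O(\Lambda\eta).
\end{equation*}
Next, $T_{\overline f}\psi_{\leq N}=T_G$, where $G:=z\overline f-\sigma\partial_{\overline z}\overline f$ satisfies $|DG|\lesssim\Lambda$. The function $x\mapsto\psi_{>N}(x)\Omega$ only contains frequencies above $N$. Using Plancherel's theorem, \eqref{eq:high}, \eqref{eq:AW-CS}, and \eqref{eq:v-H1}, we find that
\begin{equation*}
\big|\Ex\langle T_{\overline G}\Omega,\psi_{>N}\Omega\rangle\big|
\leq N^{-1}\big(\Ex\|\partial_xT_{\overline G}\Omega\|^2\big)^{1/2}\eta^{1/2}
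\lesssim\Lambda\big(\hbar\,\Ex|\partial_xv|^2\big)^{1/2}\eta^{1/2}\lesssim\Lambda\eta.
\end{equation*}
The contribution of $\psi_{>N}^2$ is $O(\Lambda\eta)$ by \eqref{eq:pair-1}. We also have $2\Re(z^2\overline f)-|f|^2=|z|^4-|z^2-f|^2$. Finally, \eqref{eq:high} and \eqref{eq:AW} give $L^{-1}\Tr(\cN\Gamma)=\Ex|v|^2+O(\eta)$. In view of \eqref{eq:truncation}, inequality \eqref{eq:square} therefore yields \eqref{eq:lower-2} with $v$ in place of $w$.

\smallskip
\emph{Step 2: The entropy.} Under the lower symbol of $\Gamma_0$, the coefficients $v_k$ are independent complex Gaussians with variances $\hbar/(1-e^{-\hbar\langle k\rangle^2})$. Let $\alpha$ be the multiplier with symbol
\begin{equation*}
\alpha_k:=\Big(\frac{1-e^{-\hbar\langle k\rangle^2}}{\hbar\langle k\rangle^2}\Big)^{1/2},\qquad\text{so that}\qquad0\leq1-\alpha_k\leq\min(1,\hbar\langle k\rangle^2).
\end{equation*}
We define $w:=\alpha v+P_{>N}\phi_0$, where $\phi_0$ has law $\cg_L$ and is independent of $v$. Applied to $\Gamma_0$, this construction produces exactly the measure $\cg_L$. The second bound in \eqref{eq:lower-1} thus follows from the monotonicity of relative entropy. The first bound follows from \eqref{eq:v-H1} and $\Ex|P_{>N}\phi_0|^2\lesssim N^{-1}$.

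\smallskip
\emph{Step 3: Replacing $v$ by $w$.} Since $\phi_0$ is centered and independent of $v$, Taylor's formula and \eqref{eq:truncation-bounds} give
\begin{equation*}
\Ex V_\Lambda(w)-\Ex V_\Lambda(v)=\Ex\big[DV_\Lambda(v)\cdot(\alpha-1)v\big]+O(\Lambda\eta).
\end{equation*}
By Plancherel's theorem and $DV_\Lambda(0)=0$,
\begin{equation*}
\Big|\int DV_\Lambda(v)\cdot(\alpha-1)v\,\dd x\Big|\leq\hbar\|DV_\Lambda(v)\|_{H^1}\|v\|_{H^1}\lesssim\Lambda\hbar\|v\|_{H^1}^2.
\end{equation*}
Together with \eqref{eq:v-H1}, this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:states}}\label{sec:coupling}

We now fix $\Lambda:=C_0\ell$, where $C_0$ is so large that $e^{-c\Lambda}\leq\hbar$ in Proposition \ref{prop:stability}.

\begin{proposition}[Equilibrium estimates]\label{prop:equilibrium}
The estimate \eqref{eq:free-energy} holds, and
\begin{equation}\label{eq:equilibrium}
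\eta\lesssim\hbar^{1/2},\qquad R_\Lambda\lesssim\hbar^{1/2}\ell,\qquad L^{-1}\Tr(\cW\Gamma)\lesssim\ell^2.
\end{equation}
Moreover, $v$ can be coupled to a field $\phi$ with law $\mu_L$ so that
\begin{equation}\label{eq:v-phi}
\Ex|v-\phi|^2\lesssim\hbar^{1/2}\ell^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:variational}, Lemma \ref{lem:lower}, and Lemma \ref{lem:upper},
\begin{equation}\label{eq:chain}
L^{-1}\cH(\Gamma|\Gamma_0)+\Ex V_\Lambda(w)+\tfrac12R_\Lambda
\leq-L^{-1}\log(Z/Z_0)+C\Lambda\eta
\leq-L^{-1}\log\cZ_L+C'\Lambda\eta.
\end{equation}
We have $V_\Lambda\geq-C$, and $-\log\cZ_L\lesssim L$ by Jensen's inequality. Hence $L^{-1}\cH(\Gamma|\Gamma_0)\lesssim1+\Lambda\eta$. The variational principle for $H_0/2$ and the bound $Z_0\geq1$ give
\begin{equation*}
\tfrac12\Tr(H_0\Gamma)-\cH(\Gamma|\Gamma_0)\leq\log\Tr e^{-H_0/2}=-\sum_k\log\big(1-e^{-\hbar\langle k\rangle^2/2}\big)\lesssim L\hbar^{-1/2}.
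\end{equation*}
It follows that $\eta\lesssim\hbar\Lambda\eta+\hbar^{1/2}$. Since $\eta$ is finite and $\hbar\Lambda$ is small, we obtain $\eta\lesssim\hbar^{1/2}$.

Now \eqref{eq:chain} and \eqref{eq:lower-1} show that
\begin{equation*}
L^{-1}\cF_\Lambda(\Law(w))+\tfrac12R_\Lambda\leq L^{-1}\big(\log\cZ_L-\log(Z/Z_0)\big)+C\hbar^{1/2}\ell\lesssim\hbar^{1/2}\ell.
\end{equation*}
By Proposition \ref{prop:stability}, the first term on the left is at least $-C\hbar$. This proves \eqref{eq:free-energy} and the bound on $R_\Lambda$. The same proposition gives $W_2(\Law(w),\mu_L)^2\lesssim L\hbar^{1/2}\ell^2$, which together with \eqref{eq:lower-1} yields \eqref{eq:v-phi}. Finally, $L^{-1}\Tr(\cW\Gamma)\lesssim R_\Lambda+\|f_\Lambda\|_{L^\infty}^2\lesssim\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:states}]
Only \eqref{eq:initial} remains. Let $(v,\phi)$ be as in \eqref{eq:v-phi}, and define
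\begin{equation*}
\Omega:=\Tr(\Pi(v)\Gamma)^{-1/2}\,\Gamma^{1/2}\Pi(v)^{1/2}.
\end{equation*}
Since $\int\Pi(v)\dd v=1$, this is a random root of $\Gamma$. Using $\int\overline{v_k}\Pi(v)\dd v=\psi_k^*$, we compute for $|k|\leq N$ that
\begin{equation*}
\E\|(\psi_k-v_k)\Omega\|^2=\Tr(\psi_k^*\psi_k\Gamma)+\Tr(\psi_k\psi_k^*\Gamma)-2\Tr(\psi_k^*\Gamma^{1/2}\psi_k\Gamma^{1/2})=\big\|[\psi_k,\Gamma^{1/2}]\big\|^2.
\end{equation*}
We evaluate the right-hand side in a common eigenbasis of $H$ and $\cN$, in which $\Gamma$ has eigenvalues $p_i$. From $(\sqrt p-\sqrt q)^2\leq\frac14(p-q)(\log p-\log q)$, we obtain
\begin{equation*}
\big\|[\psi_k,\Gamma^{1/2}]\big\|^2\leq\frac14\sum_{i,j}|(\psi_k)_{ij}|^2(p_i-p_j)(\log p_i-\log p_j)=\frac14\Tr\big([\psi_k,[H,\psi_k^*]]\Gamma\big).
\end{equation*}
The sums converge absolutely because all powers of $H$ have finite expectation in $\Gamma$. By \eqref{eq:commutators} and $L^{-1}\Tr(\cN\Gamma)\leq\eta/\hbar$, the last expression is $\lesssim\hbar^2N^2=\hbar$. Summing over the $O(LN)$ frequencies gives $\Ex\|(\psi_{\leq N}-v)\Omega\|^2\lesssim\hbar^{1/2}$. Combined with \eqref{eq:high} and \eqref{eq:v-phi}, this shows that $\Ex\|(\psi-\phi)\Omega\|^2\lesssim\hbar^{1/2}\ell^2$.

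Finally, let $U_y$ be the translation by $y$ on Fock space. We replace $(\phi,\Omega)$ by $(\phi(\cdot-y),U_y\Omega)$, where $y$ is independent and uniformly distributed on $\T_L$. The result is a translation-invariant coupling with the same average cost, and it therefore satisfies \eqref{eq:initial} at every point.
\end{proof}

\section{Difference estimates}\label{sec:difference}

In this section, we prove a precise form of \eqref{eq:heuristic}. We call a random field $w$ \emph{admissible} if $\sup_x\E\exp(c_*|w(x)|^3)\leq C_*$, with the constants of Lemma \ref{lem:tails}. We fix $M:=C_1\ell^{2/3}$, where $C_1$ is so large that every admissible field satisfies
\begin{equation}\label{eq:admissible}
\Ex\big[|w|^6\ind_{|w|^2>M}\big]\leq\hbar^{12}.
\end{equation}
For small $\hbar$, we have $\Lambda_0\leq M\leq\Lambda$. The following lemma makes no assumption on the joint law of $w$ and $\Omega$. This is essential, since only the marginals of a coupling are preserved by the dynamics.

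\begin{lemma}[Nonlinear estimates]\label{lem:nonlinear}
Let $w$ be admissible, let $\Omega$ be a random root of $\Gamma$, and let $d:=\Ex\|(\psi-w)\Omega\|^2$. Then
\begin{equation}\label{eq:nonlinear}
\Ex\|w(\psi-w)\Omega\|^2+\Ex\|(\psi-w)^2\Omega\|^2+\Ex\Big[|w|^2\big|\langle\Omega,(\psi-w)^2\Omega\rangle\big|\Big]\lesssim Md+\hbar^{1/2}\ell^3.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Two bounds that do not involve $w$.} We claim that
\begin{equation}\label{eq:auxiliary}
\Ex\|\psi\Omega\|^3\lesssim\hbar^{-1/2}\qquad\text{and}\qquad\Ex\|(\psi^2-T_{f_M})\Omega\|^2\lesssim\hbar^{1/2}\ell^3.
\end{equation}
For a cell $I$, let $X_I:=\int_I\|\psi\Omega\|^2\dd x=\langle\Omega,\rho(I)\Omega\rangle$ and $Y_I:=\int_I\|\partial_x\psi\Omega\|^2\dd x$. Then $\sup_I\|\psi\Omega\|^2\lesssim X_I+(X_IY_I)^{1/2}$, and therefore
\begin{equation*}
\int_I\|\psi\Omega\|^3\dd x\lesssim X_I^{3/2}+X_I^{5/4}Y_I^{1/4}\lesssim1+X_I^2+Y_I.
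\end{equation*}
Since $\E X_I^2\leq\Tr(\rho(I)^2\Gamma)$, the first bound follows from Lemma \ref{lem:superstability} and \eqref{eq:equilibrium}.

The function $f_\Lambda-f_M$ vanishes for $|z|^2\leq M$, is bounded by $C\Lambda$, and has Lipschitz constant $\lesssim\Lambda^{1/2}$. With $(v,\phi)$ as in \eqref{eq:v-phi}, it follows from \eqref{eq:AW-CS} that
\begin{equation*}
\Ex\|T_{f_\Lambda-f_M}\Omega\|^2\leq\Ex|(f_\Lambda-f_M)(v)|^2\lesssim\Lambda\,\Ex|v-\phi|^2+\Lambda^2\bP(|\phi(0)|^2>M)\lesssim\hbar^{1/2}\ell^3.
\end{equation*}
Together with the estimate of $R_\Lambda$, this proves the second bound.

\smallskip
\emph{Step 2: The first term.} The region $|w|^2\leq M$ contributes at most $Md$. By H\"older's inequality, \eqref{eq:admissible}, and \eqref{eq:auxiliary}, the region $|w|^2>M$ contributes
\begin{equation*}
\lesssim\big(\Ex|w|^6\ind_{|w|^2>M}\big)^{1/3}\big(\Ex\|\psi\Omega\|^3\big)^{2/3}+\Ex|w|^4\ind_{|w|^2>M}\lesssim\hbar^3.
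\end{equation*}

\emph{Step 3: The second term.} Where $|w|^2\leq M$, we write
\begin{equation*}
(\psi-w)^2=(\psi^2-T_{f_M})-2w\psi_{>N}+T_G,\qquad G(z):=f_M(z)-2wz+w^2.
\end{equation*}
Here $G(w)=0$ and $|DG|\lesssim M^{1/2}$, so that $|G(z)|^2\lesssim M|z-w|^2$. By \eqref{eq:AW-CS} and \eqref{eq:AW},
\begin{equation*}
\|T_G\Omega\|^2\lesssim M\big(\|(\psi_{\leq N}-w)\Omega\|^2+\sigma\big).
\end{equation*}
Using \eqref{eq:auxiliary} and \eqref{eq:high}, we see that this region contributes $\lesssim M(d+\eta)+\hbar^{1/2}\ell^3$. Where $|w|^2>M$, we instead write
\begin{equation*}
(\psi-w)^2=(\psi^2-T_{f_M})+(T_{f_M}-w^2)-2w(\psi-w).
\end{equation*}
The middle operator has norm $\lesssim|w|^2$. The three summands are thus controlled by \eqref{eq:auxiliary}, \eqref{eq:admissible}, and Step 2, respectively.

\smallskip
\emph{Step 4: The third term.} By \eqref{eq:pair-2}, the region $|w|^2\leq M$ contributes $\lesssim M(d+\eta)$. On its complement, the integrand is at most $|w|^4+\|(\psi-w)^2\Omega\|^2$, and we use \eqref{eq:admissible} and Step 3.
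\end{proof}

\begin{proposition}[Difference estimate]\label{prop:difference}
Let $(\phi,\Omega)$ be a coupling, let $u$ solve \eqref{eq:NLS} with $u(0)=\phi$, and let $\Omega_t:=e^{-itH/\hbar}\Omega$. Then $D(t):=\Ex\|(\psi-u(t))\Omega_t\|^2$ satisfies
\begin{equation}\label{eq:difference}
D(t)\leq e^{CM|t|}\big(D(0)+CM^{-1}\hbar^{1/2}\ell^3\big)\qquad\text{for all }t\in\R.
\end{equation}
\end{proposition}

\begin{proof}
Both $\mu_L$ and $\Gamma$ are invariant, so $(u(t),\Omega_t)$ is a coupling for every $t$. In particular, $u(t)$ is admissible and $D$ is bounded. Let
\begin{equation*}
m(t,x):=\langle\Omega_t,\psi(x)\Omega_t\rangle\qquad\text{and}\qquad q(t,x):=\langle\psi(x)\Omega_t,\psi(x)^2\Omega_t\rangle.
\end{equation*}
Then
\begin{equation}\label{eq:D-expanded}
D(t)=L^{-1}\Tr(\cN\Gamma)+\Ex|\phi|^2-2\Re\Ex\big[\overline{u(t)}m(t)\big].
\end{equation}
Almost surely, $\Omega$ has finite energy. By conservation of energy and $H\geq\frac12(H_0+\cW)-C_L$, the functions $\psi\Omega_t$ and $\psi^2\Omega_t$ are then bounded in $H^1_x\subset L^\infty_x$ and in $L^2_x$, respectively, uniformly in $t$. Hence $m,q\in L^\infty_tL^2_x$. We apply \eqref{eq:commutators} between consecutive particle sectors and sum over the sectors by dominated convergence. This shows that
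\begin{equation*}
i\partial_tm+\Delta m=\kappa m+q
\end{equation*}
in the sense of distributions. By invariance and Fubini's theorem, $|u|^2u\in L^2_{t,\mathrm{loc}}L^2_x$ almost surely. Thus $u$ and $m$ satisfy Duhamel's formula in $L^2(\T_L)$ with the same unitary group. It follows that $\int\overline um\,\dd x$ is absolutely continuous in $t$, and that
\begin{equation*}
\frac{\dd}{\dd t}\Re\int\overline um\,\dd x=\Im\int\big(\overline uq-|u|^2\overline um\big)\dd x.
\end{equation*}
On the other hand,
\begin{equation*}
\overline u\langle\psi\Omega_t,(\psi-u)^2\Omega_t\rangle=\overline uq-2|u|^2\|\psi\Omega_t\|^2+|u|^2u\overline m,
\end{equation*}
which has the same imaginary part as the integrand above. Writing $\psi=(\psi-u)+u$ in the first argument and using \eqref{eq:D-expanded}, we arrive at
\begin{equation*}
D(t)-D(0)=-2\int_0^t\Im\Ex\Big[\big\langle u(\psi-u)\Omega_s,(\psi-u)^2\Omega_s\big\rangle+\overline u^2\big\langle\Omega_s,(\psi-u)^2\Omega_s\big\rangle\Big]\dd s.
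\end{equation*}
By Lemma \ref{lem:nonlinear}, the expectation of the modulus of the bracket is $\lesssim MD(s)+\hbar^{1/2}\ell^3$. This justifies the exchange of the integrals, and Gronwall's inequality gives \eqref{eq:difference}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:dynamics}]
Let $(\phi,\Omega)$ be the coupling from Theorem \ref{thm:states}. We use the notation of Proposition \ref{prop:difference}.

\smallskip
\emph{Step 1: The field.} Both flows commute with translations, so the left-hand side of \eqref{eq:main-field} equals $D(t)$ for every $x$. From \eqref{eq:initial}, \eqref{eq:difference}, and $M\lesssim\ell$, we obtain
\begin{equation}\label{eq:MD}
MD(t)\lesssim\hbar^{1/2}\ell^3e^{CM|t|}.
\end{equation}
Since $M=C_1\ell^{2/3}\geq1$, this proves \eqref{eq:main-field}.

\smallskip
\emph{Step 2: The density.} By translation invariance, we may assume that $\chi$ is supported in a cell $I$. Let $w:=\zeta_N*u(t)$. This field is admissible by Jensen's inequality, and \eqref{eq:mollifier} gives
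\begin{equation}\label{eq:w-bounds}
\Ex|w-u(t)|^4\lesssim\hbar\qquad\text{and}\qquad\Ex|\partial_xw|^2\lesssim\hbar^{-1/2}.
\end{equation}
By the first bound and \eqref{eq:MD}, the right-hand side of \eqref{eq:nonlinear} for the pair $(w,\Omega_t)$ is $\lesssim\varepsilon:=\hbar^{1/2}\ell^3e^{CM|t|}$.

Let $\widetilde\psi:=\psi-w$ and $\widetilde\rho(\chi):=\int\chi\widetilde\psi^*\widetilde\psi\,\dd x$. Since $w$ is smooth, a Weyl operator conjugates $\psi$ into $\widetilde\psi$, and Lemma \ref{lem:superstability} holds with $\widetilde\psi$ in place of $\psi$. We take expectations and use translation invariance. Together with \eqref{eq:equilibrium}, \eqref{eq:nonlinear}, and \eqref{eq:w-bounds}, this gives
\begin{equation*}
\E\|\widetilde\rho(\chi)\Omega_t\|^2\leq\E\|\widetilde\rho(I)\Omega_t\|^2
\lesssim\hbar\,\Ex\big(\|\widetilde\psi\Omega_t\|^2+\|\partial_x\widetilde\psi\Omega_t\|^2\big)+\Ex\|\widetilde\psi^2\Omega_t\|^2\lesssim\varepsilon.
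\end{equation*}
Now let $A:=\int\chi\overline w\widetilde\psi\,\dd x$, so that $\rho(\chi)-\int\chi|w|^2\dd x=\widetilde\rho(\chi)+A+A^*$. By \eqref{eq:nonlinear}, we have $\E\|A\Omega_t\|^2\lesssim\Ex\|w\widetilde\psi\Omega_t\|^2\lesssim\varepsilon$. The same bound holds for $A^*$, because $[A,A^*]=\hbar\|\chi w\|_{L^2}^2$. By \eqref{eq:w-bounds}, replacing $|w|^2$ by $|u(t)|^2$ costs $O(\hbar^{1/2})$ in mean square. This proves \eqref{eq:main-density}.

\smallskip
\emph{Step 3: Optimality.} Since $(u(t),\Omega_t)$ is again a coupling, it suffices to consider an arbitrary coupling at $t=0$. For $0<y\leq1$, Proposition \ref{prop:equilibrium} gives
\begin{equation*}
\Ex\|(\psi(\cdot+y)-\psi)\Omega\|^2\leq y^2L^{-1}\Tr(H_0\Gamma)\lesssim y^2\hbar^{-1/2}.
\end{equation*}
In contrast, $\Ex|\phi(\cdot+y)-\phi|^2\gtrsim y$ by Lemma \ref{lem:tails}. The triangle inequality yields $2D(0)^{1/2}\geq cy^{1/2}-Cy\hbar^{-1/4}$. If $y$ is a small multiple of $\hbar^{1/2}$, this shows that $D(0)\gtrsim\hbar^{1/2}$.
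\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:correlations}]
We use the coupling from Theorem \ref{thm:dynamics} and the identity $\Tr(\Gamma A^*B)=\E\langle A\Omega,B\Omega\rangle$. For \eqref{eq:corr-2} and \eqref{eq:corr-3}, the error bound follows from \eqref{eq:main-field}, \eqref{eq:main-density}, Lemma \ref{lem:tails}, and Cauchy--Schwarz.

For \eqref{eq:corr-1}, denote the quantum and classical factors by $W_j$ and $w_j$, and let $A_j:=\psi(t_j,f_j)-\int\overline{f_j}u_L(t_j)\dd x$. Then $W_j=w_je^{i(A_j+A_j^*)}$, and hence
\begin{equation*}
\|(W_j-w_j)\Omega\|\leq\|(A_j+A_j^*)\Omega\|\leq2\|A_j\Omega\|+\hbar^{1/2}\|f_j\|_{L^2}.
\end{equation*}
By \eqref{eq:main-field}, we have $\E\|A_j\Omega\|\leq\|f_j\|_{L^1}\delta_\hbar(T)^{1/2}$. The $W_j$ are unitary and the $w_j$ are scalars of modulus one, so that
\begin{equation*}
\|(W_1\cdots W_n-w_1\cdots w_n)\Omega\|\leq\sum_{j=1}^n\|(W_j-w_j)\Omega\|.
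\end{equation*}
Pairing with $\Omega$ and taking expectations proves the error bound. Finally, the classical quantities for $u_L$ converge to those for $u_\infty$, by Proposition \ref{prop:limit} and the uniform moment bounds in Lemma \ref{lem:tails}.
\end{proof}

\appendix
\section{A Talagrand inequality that is uniform in the volume}\label{sec:talagrand}

We deduce Proposition \ref{prop:talagrand} from a logarithmic Sobolev inequality. For $\kappa>0$, the latter follows from convexity. For general $\kappa$, we use the recursion of Cesi \cite{C01}, which was developed for lattice spin systems. It rests on the following quasi-factorization of the entropy, which is a variant of \cite[Proposition 2.1]{C01}. We write $\Ent f:=\E[f\log f]-\E f\log\E f$.

\begin{lemma}\label{lem:factorization}
Let $X_1,X_2$ be random variables whose joint law has a density with values in $[1-\varepsilon,1+\varepsilon]$ with respect to the product of the marginals. For every bounded random variable $f\geq0$,
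\begin{equation*}
(1-2\varepsilon)\Ent f\leq\E\Ent(f|X_1)+\E\Ent(f|X_2).
\end{equation*}
\end{lemma}

\begin{proof}
Assume that $\E f=1$, and let $f_i:=\E[f|X_i]$. By the inequalities of Jensen and Pinsker,
\begin{align*}
\Ent f_1+\Ent f_2-\Ent f&=\E\Big[f\log\frac{f_1f_2}{f}\Big]\leq\log\E[f_1f_2]\leq\E[(f_1-1)(f_2-1)]\\
&\leq\varepsilon\,\E|f_1-1|\,\E|f_2-1|\leq2\varepsilon\Ent f.
\end{align*}
The claim follows because $\E\Ent(f|X_i)=\Ent f-\Ent f_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:talagrand}]
Below, $F$ is a function of finitely many real-linear functionals on $L^2$, which is bounded and has bounded derivatives. Let $\gamma(r)$ be the best constant such that
\begin{equation}\label{eq:LSI}
\Ent(F^2)\leq\gamma(r)\,\E\|\nabla F\|_{L^2(J)}^2
\end{equation}
holds under $\mu_J^{z,z'}$ for all such $F$, all $|J|\leq r$, and all $z,z'\in\C$.

\smallskip
\emph{Step 1: Short intervals.} The potential $V$ is the sum of a convex function and a bounded function, and the covariance of $\cg_J^{z,z'}$ is at most one. The Bakry--\'Emery criterion and the Holley--Stroock perturbation lemma (see \cite[Chapter 5]{BGL14}), applied to finite-dimensional approximations, give $\gamma(r)\leq Ce^{Cr}$. For the same reason, $\mu_L$ satisfies \eqref{eq:LSI} with the constant $Ce^{CL}$.

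\smallskip
\emph{Step 2: Long intervals.} Let $J=[0,r]$ with $r$ large, let $d:=r^{1/2}$, and let $[s,s+d]\subset[r/3,2r/3]$. Let $X_1$ and $X_2$ be the restrictions of the field to $[0,s]$ and $[s+d,r]$. By the Markov property and \eqref{eq:IU}, the density in Lemma \ref{lem:factorization} is
\begin{equation*}
\frac{\sK_d(\phi(s),\phi(s+d))\,\sK_r(z,z')}{\sK_{r-s}(\phi(s),z')\,\sK_{s+d}(z,\phi(s+d))}=1+O(e^{-cd}).
\end{equation*}
The conditional measures live on $[s,r]$ and $[0,s+d]$, which have length at most $2r/3$. Hence
\begin{equation*}
\Ent(F^2)\leq(1+Ce^{-cd})\,\gamma(2r/3)\,\E\Big[\|\nabla F\|_{L^2(J)}^2+\|\nabla F\|_{L^2([s,s+d])}^2\Big].
\end{equation*}
We average over $\lfloor r^{1/2}/3\rfloor$ non-overlapping choices of $[s,s+d]$. Applying the result to all lengths in $(2r/3,r]$, we obtain $\gamma(r)\leq(1+Cr^{-1/2})\gamma(2r/3)$. By iteration and Step 1, $\sup_r\gamma(r)<\infty$.

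\smallskip
\emph{Step 3: The circle.} For large $L$, we apply Lemma \ref{lem:factorization} to $\mu_L$ and the restrictions of the field to $[0,L/4]$ and $[L/2,3L/4]$. By \eqref{eq:IU}, we can take $\varepsilon=Ce^{-cL}$. Both conditional measures are covered by Step 2. Thus $\mu_L$ satisfies \eqref{eq:LSI} with a constant independent of $L$, and so does its image under $P_{\leq K}$ for every $K$. In Euclidean space, a logarithmic Sobolev inequality implies Talagrand's inequality with a constant that does not depend on the dimension \cite{OV00,BGL01}. Therefore
\begin{equation*}
W_2\big((P_{\leq K})_\#\nu,(P_{\leq K})_\#\mu_L\big)^2\lesssim\cH\big((P_{\leq K})_\#\nu\,\big|\,(P_{\leq K})_\#\mu_L\big)\leq\cH(\nu|\mu_L).
\end{equation*}
Letting $K\to\infty$ completes the proof.
\end{proof}

\end{document}
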